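\documentclass[11pt,a4paper]{article}
\usepackage[body={155mm,230mm},top=34mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\bR{\mathbb{R}}
\def\eps{\varepsilon}
\def\A{\mathsf{A}}
\def\cW{\mathcal{W}}
\def\cK{\mathcal{K}}
\def\cI{\mathcal{I}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\In{\operatorname{In}}
\def\Out{\operatorname{Out}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Uniqueness problem for the mean curvature flow of entire graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the mean curvature flow of an entire graph over $\bR^n$. Ecker and Huisken proved that this flow exists for all time, with no condition on the initial function at infinity. It is known to be unique when $n=1$. We prove that uniqueness fails for every $n\ge2$. Two types of initial conditions are constructed: 1) smooth bounded functions on $\bR^n$ with arbitrarily small supremum norm, and 2) smooth proper functions on $\bR^2$ with linear growth. Each has a continuum of solutions, smooth up to the initial time, two of which are strictly ordered at all positive times. In the first case the solutions are bounded, so no restriction on the growth of the solution can restore uniqueness. The main tool is comparison with solutions that take infinite boundary values.
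\end{abstract}

\vspace{0.5cm}
\noindent\textbf{2020 Mathematics Subject Classification.} 35A02, 35B51, 35K93, 53E10.

\smallskip
\noindent\textbf{Keywords.} Mean curvature flow, entire graph, non-uniqueness, singular boundary value, barrier.

\section{Introduction and definitions}

A family of hypersurfaces moves by mean curvature if its normal velocity equals its mean curvature. For the graphs of functions $u(\cdot,t):\bR^n\to\bR$ this motion is described by the Cauchy problem
\begin{equation}\label{eq:mcf}
\partial_t u=\A(Du):D^2u,\qquad u(\cdot,0)=u_0,\qquad\text{where }\ \A(q)=I-\frac{q\otimes q}{1+|q|^2}.
\end{equation}
By a \emph{solution} we mean a function that is continuous on $\bR^n\times[0,\infty)$, smooth for $t>0$, and satisfies \eqref{eq:mcf}. Ecker and Huisken constructed a solution for Lipschitz $u_0$ in \cite{EH89}, and for every locally Lipschitz $u_0$ in \cite{EH91}. Unlike for the heat equation, no growth condition is needed. Their theorem leaves open whether $u_0$ determines the solution. We call this question the \emph{``uniqueness problem''}.

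For $n=1$ the answer is positive \cite{CZ,BBL03,DS}. For $n\ge2$ it is positive under extra assumptions. The comparison theorem of \cite{GGIS} covers uniformly continuous data, and \cite{BBBL} allows a limited polynomial growth of $Du_0$. The works \cite{BBL02,BCL} treat data that are convex, or convex at infinity. Solutions with bounded curvature are unique by \cite{CY}. The closest work is that of Daskalopoulos and S\'aez \cite{DS}, who prove uniqueness for rotationally symmetric graphs, and for proper graphs under a uniform lower bound on the second fundamental form. To our knowledge the general case has remained open, even for bounded smooth $u_0$. We settle it in the negative, in every dimension $n\ge2$.

Our way of arguing has an analogue in the work of Samuel, Popier and Sezer \cite{SPS} on backward stochastic differential equations. They study the terminal value $\infty\cdot\mathbf 1_{\{\tau\le S\}}$, where $S$ and $\tau$ are stopping times. In \cite[Section 5.2]{SPS} they bound the solution by the solution of the same nonlinear equation with value $\infty$ at time $\tau$. This bound needs no information on what happens at $\tau$, and it is finite before $\tau$. It therefore shows that the prescribed value is attained on the event $\{S<\tau\}$. In their one-dimensional example the bound is an explicit solution that is infinite at both ends of an interval.

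Equation \eqref{eq:mcf} also has such a solution, the grim reaper. We use it to protect a part of the graph until an explicit time $\tau$, whatever the graph does elsewhere. A second barrier brings a prescribed height to the same place at a time $S$. We then show that this height is attained where $S<\tau$. The proofs below are deterministic.

The picture behind the construction is the following. A thin wall of thickness $w$ in the graph retracts along its free edge with speed $\pi/w$, and a thin channel fills up in the same way. Place many parallel walls and channels of equal thickness next to a plateau of height $m$. Where they meet the plateau, the walls have a free edge above the level $m$ and the channels have one below it. The two fronts advance together and leave behind a flat region of height close to $m$. The height of the plateau is thus copied across a unit distance in a time of order $w$. The copy can serve as the plateau for a second, thicker family of walls. An infinite chain of such families brings an arbitrary height in from infinity.

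The fast retraction of thin regions is a known phenomenon. It underlies Ilmanen's examples of non-uniqueness for the flow of non-compact sets \cite{Il}, which are not graphs, and the delayed regularity of graphical curves studied in \cite{ST}. The barrier in Lemma \ref{l:wall} is modeled on the ancient pancakes of \cite{BLT}.

The results are arranged as follows. Section \ref{s:barriers} collects the comparison lemmas, and Section \ref{s:strip} shows that the initial values on a very thin strip have little effect. Section \ref{s:comb} proves that one family of walls transmits a height. Section \ref{s:chain} links infinitely many families and gives a general non-uniqueness result (Theorem \ref{t:chain}). Section \ref{s:bounded} deduces the main result (Theorem \ref{t:bounded}): \emph{for every $n\ge2$ there is a bounded smooth $u_0$ for which \eqref{eq:mcf} has a continuum of bounded smooth solutions}. Section \ref{s:proper} gives a proper example in the plane (Theorem \ref{t:proper}), so properness alone does not suffice in the theorem of \cite{DS}. The next two subsections contain the known results that we use and one new definition.

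\subsection{Regular data}

We take $n=2$ until Section \ref{s:bounded}. We write $p=(x,y)$ for a point of the plane, $z$ for the height, and $\jb p=\sqrt{1+|p|^2}$. For $Q=(x,z)$, the point $(x,y,z)$ is denoted by $(Q;y)$. It is \emph{below the graph} of $u$ at time $t$ if $z<u(x,y,t)$. The equation is invariant under isometries of the plane, time shifts, addition of constants, and $u\mapsto-u$.

A solution is \emph{regular} if it is smooth on $\bR^2\times[0,\infty)$ and $u$, $Du$, $D^2u$ are bounded on $\bR^2\times[0,T]$ for every $T$. We use two standard facts.
\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item\label{A1} If $u_0$ is smooth and bounded with all its derivatives, then \eqref{eq:mcf} has a regular solution \cite{EH89,LSU}.
\item\label{A2} Let $u_0$ be smooth and let $(u^N)$ be a locally uniformly bounded sequence of regular solutions. Suppose that on each compact set $u^N(\cdot,0)=u_0$ for all large $N$. Then a subsequence converges in $C^\infty_{loc}(\bR^2\times[0,\infty))$ to a solution with initial value $u_0$.
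\end{enumerate}
The second fact follows from the local gradient estimate \cite[Theorem 2.1]{EH91}, which holds up to $t=0$, and the local estimates for uniformly parabolic quasilinear equations \cite{LSU}.

\subsection{Singular boundary values and admissible levels}

For $c>0$ and $|y|<\pi/(2c)$ put
\begin{equation}\label{eq:gamma}
\gamma_c(y)=-\frac1c\log\cos(cy),\qquad\text{so that}\qquad \gamma_c\ge0,\qquad \gamma_c''=c\,(1+\gamma_c'^{\,2}).
\end{equation}
The function $ct+\gamma_c(y)$ is the grim reaper. It solves the equation in a strip of width $\pi/c$ and is infinite on the boundary of the strip.

Let $0<a<2$ and $m<H$. In the $(x,z)$-plane define
\[
\cW=\Big(\big(-\tfrac12,\tfrac{13}2\big)\times(-\infty,m)\Big)\cup\Big(\big(0,\tfrac{13}2\big)\times(-\infty,H)\Big),
\qquad \tau(Q)=a\,\dist(Q,\bR^2\setminus\cW).
\]
The set $\cW$ is the side view of a wall of height $H$ attached to a plateau of height $m$. We will see that a wall of thickness $ah$ survives at $Q$ until about the time $h\tau(Q)/\pi$.

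\begin{definition}\label{d:adm}
A quadruple $(a,m,H,m')$ is \emph{admissible} if there is an affine path $P(s)=(\xi(s),\zeta(s))$, $0\le s\le3$, such that:
\begin{enumerate}[label=\textbf{\textup{(B\arabic*)}}]
\item\label{B1} $\xi(0)<0$, $\xi(3)\ge\frac52$, and $\zeta(s)>m'$ whenever $\xi(s)\in[\frac12,\frac52]$;
\item\label{B2} $|P'|<1/(2-a)$;
\item\label{B3} $s<\tau(P(s))$ for all $s\in[0,3]$.
\end{enumerate}
\end{definition}

Here $s$ plays the role of $S$. Condition \ref{B2} allows the filling of a channel to follow the path, and \ref{B3} says that it arrives while the neighboring walls are still there.

\section{Barriers}\label{s:barriers}

The first two lemmas are forms of the maximum principle that allow infinite boundary values.

\begin{lemma}\label{l:comp}
Let $v$ be a regular solution and let $O\subset\bR^2$ be open. Let $\psi:\overline O\times[0,T]\to[-\infty,\infty)$ be continuous and bounded above. Suppose that in $O\times(0,T]$ it is finite and smooth and satisfies $\partial_t\psi\le\A(D\psi):D^2\psi$. If $\psi\le v$ at $t=0$ and on $\partial O\times[0,T]$, then $\psi\le v$ everywhere.
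\end{lemma}

\begin{proof}
The map $\A$ is Lipschitz and $D^2v$ is bounded. Hence $w=\psi-v$ satisfies
\[
\partial_tw\le\A(D\psi):D^2w+L|Dw|
\]
for some constant $L$. If $w$ is positive somewhere, then for small $\eta>0$ the function $w-\eta(\jb p+(L+3)t)$ has a positive maximum in $O\times(0,T]$. At that point $|Dw|\le\eta$, $D^2w\le\eta I$ and $\partial_tw\ge(L+3)\eta$. Since $0\le\A\le I$, this contradicts the inequality above.
\end{proof}

In particular regular solutions are unique and depend monotonically on their initial values. Taking $\psi=-\Gamma(\jb p+2t)$ with $\Gamma>0$ shows that, for a regular solution,
\begin{equation}\label{eq:linear}
v(\cdot,0)\ge-\Gamma\jb p\quad\Longrightarrow\quad v(\cdot,t)\ge-\Gamma(\jb p+2t).
\end{equation}

Below, $\tr_\Pi$ denotes the trace of a quadratic form on a plane $\Pi\subset\bR^3$.

\begin{lemma}\label{l:avoid}
Let $v$ be a solution and let $O\subset\bR^2$ be open. Let $\Phi:\overline O\times\bR\times[0,T]\to[-\infty,\infty)$ be continuous, with $\{\Phi\ge0\}$ compact. Put $\cK_t=\{\Phi(\cdot,t)\ge0\}$ and assume the following.
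\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $\cK_0$ is below the graph at time $0$. The points of $\cK_t$ over $\partial O$ are below the graph at time $t$.
\item Near each of its zeros over $O$ the function $\Phi$ is smooth. At each such zero, $\partial_t\Phi<\tr_\Pi D^2\Phi$ for every plane $\Pi$ orthogonal to $D\Phi$.
\end{enumerate}
Then the graph at time $t$ does not meet $\cK_t$. In particular, a point that moves continuously in $\cK_t$ from time $0$ stays below the graph.
\end{lemma}

\begin{proof}
Put $\phi(p,t)=\Phi(p,v(p,t),t)$. If the conclusion fails, compactness gives a point $(p_*,t_*)$ with $\phi\ge0$ and $t_*$ minimal. By (i), $t_*>0$ and $p_*\in O$. At this point $\phi=0$, $D\phi=0$, $D^2\phi\le0$ and $\partial_t\phi\ge0$.

The vectors $e_i+\partial_iv\,e_3$, $i=1,2$, span the tangent plane $\Pi$ of the graph, and $\A(Dv)$ is the inverse of their Gram matrix. Thus $D\phi=0$ means that $\Pi$ is orthogonal to $D\Phi$. The chain rule and \eqref{eq:mcf} give
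\[
0\le\partial_t\phi-\A(Dv):D^2\phi=\partial_t\Phi-\tr_\Pi D^2\Phi,
\]
which contradicts (ii).
\end{proof}

\begin{lemma}\label{l:sphere}
Let $v$ be a solution with $v(\cdot,t_0)\ge m$ on the closed disc of center $p$ and radius $r$. Then $v(p,t)\ge m-r$ for $t_0\le t\le t_0+r^2/5$.
\end{lemma}

\begin{proof}
We may take $t_0=0$. Let $X_0=(p,z_0)$ with $z_0<m-r$, and let $\Phi=r^2-|X-X_0|^2-5t$. Then $\partial_t\Phi=-5$ and $\tr_\Pi D^2\Phi=-4$. By Lemma \ref{l:avoid}, $X_0$ stays below the graph up to time $r^2/5$.
\end{proof}

The next lemma bounds the lifetime of a wall from below. It makes no assumption on the solution outside the wall.

\begin{lemma}\label{l:wall}
Let $c,\rho,r>0$ and $y_0\in\bR$, and let $Q$ be a point of the $(x,z)$-plane. Suppose that $(Q';y)$ is below the graph of a solution at time $0$ whenever $|Q'-Q|\le r$ and $|y-y_0|<\pi/(2c)$. Then $(Q;y)$ is below the graph at time $t$ whenever $|y-y_0|<\pi/(2c)$ and
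\begin{equation}\label{eq:life}
\rho+(c+3/\rho)\,t+\gamma_c(y-y_0)\le r.
\end{equation}
\end{lemma}

\begin{proof}
Let $e(x,z)=\sqrt{|(x,z)-Q|^2+\rho^2}$, so that $|De|\le1$ and $0\le D^2e\le I/\rho$. Over the strip $O=\{|y-y_0|<\pi/(2c)\}$ define
\[
\Phi=r-e(x,z)-(c+3/\rho)\,t-\gamma_c(y-y_0),
\]
with $\Phi=-\infty$ over $\partial O$. Condition (i) of Lemma \ref{l:avoid} holds by assumption.

Let $\nu$ be a unit normal of a plane $\Pi$ orthogonal to $D\Phi$. If $\gamma_c'\ne0$, then $\nu$ is parallel to $D\Phi$ and
\[
1-\nu_y^2=\frac{|De|^2}{|De|^2+\gamma_c'^{\,2}}\le\frac1{1+\gamma_c'^{\,2}}.
\]
If $\gamma_c'=0$, the bound $1-\nu_y^2\le1/(1+\gamma_c'^{\,2})$ is trivial. By \eqref{eq:gamma},
\[
\tr_\Pi D^2\Phi=-\tr_\Pi D^2e-\gamma_c''\,(1-\nu_y^2)\ge-2/\rho-c>\partial_t\Phi .
\]
So Lemma \ref{l:avoid} applies. Under \eqref{eq:life}, the point $(Q;y)$ belongs to $\cK_{t'}$ for all $t'\le t$.
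\end{proof}

\section{On the effect of a thin strip}\label{s:strip}

Between two consecutive families of walls there will be a thin strip on which we have no useful information. We first bound the solution outside the strip, by a barrier that is infinite on its sides. We then use this bound as a boundary condition inside the strip.

\begin{proposition}\label{p:strip}
Let $\varphi$ be smooth and bounded above on $\bR^2$, with $D\varphi$ and $D^2\varphi$ bounded. Let $M,\eps>0$. There are $C,d_0>0$ with the following property. If $0<d\le d_0$ and $v$ is a regular solution with
\[
v(\cdot,0)\ge\varphi-M\ \text{ on }\bR^2,\qquad v(\cdot,0)\ge\varphi\ \text{ on }\{|x|\ge d\},
\]
then $v(\cdot,Cd)\ge\varphi-\eps$ on $\bR^2$.
\end{proposition}

\begin{proof}
Choose $L$ with $|\A(q):D^2\varphi|\le L$ for all $q$. A function $\psi=\varphi-Lt-\Lambda(x,t)$ satisfies the differential inequality of Lemma \ref{l:comp} as soon as
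\begin{equation}\label{eq:Lambda}
\partial_t\Lambda\ge\A_{11}(D\psi)\,\Lambda_{xx}.
\end{equation}
We have $\A_{11}(q)=(1+q_2^2)/(1+|q|^2)$, and $D\varphi$ is bounded. So there is $\kappa\ge1$, depending only on $\varphi$, such that
\[
\frac1{\kappa(1+\Lambda_x^2)}\le\A_{11}(D\psi)\le\frac\kappa{1+\Lambda_x^2}.
\]
Put $C=9\kappa M$ and let $d\le1$.

\emph{Outside the strip.} Let $\ell(r)=\log(1+1/r)$. Then $\ell''=(2r+1)\ell'^{\,2}$, and $\ell''\le1$ for $r\ge1$. Treating $r\le1$ and $r\ge1$ separately gives
\[
\frac{\sqrt d\,\ell''}{1+d\,\ell'^{\,2}}\le\frac3{\sqrt d}.
\]
Hence $\Lambda=3\kappa t/\sqrt d+\sqrt d\,\ell(|x|-d)$ satisfies \eqref{eq:Lambda} in $\{|x|>d\}$. It is nonnegative, and infinite for $|x|=d$. By Lemma \ref{l:comp}, $v\ge\varphi-\beta$ for $|x|\ge2d$ and $t\le Cd$, where
\[
\beta=LCd+3\kappa C\sqrt d+\sqrt d\,\log(1+1/d).
\]

\emph{Inside the strip.} For $|x|\le2d$ and $t\le Cd$ let
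\[
\Lambda=\beta+M\Big(1-\frac t{Cd}\Big)+4d-\frac{x^2}d .
\]
Here $|\Lambda_x|\le4$, so
\[
\A_{11}(D\psi)\Lambda_{xx}\le-\frac2{17\kappa d}\le-\frac1{9\kappa d}=\partial_t\Lambda .
\]
Also $\Lambda\ge M$ at $t=0$, and $\Lambda\ge\beta$ for $|x|=2d$. Lemma \ref{l:comp} gives $v(\cdot,Cd)\ge\varphi-LCd-\beta-4d$ for $|x|\le2d$. Both error terms tend to $0$ with $d$.
\end{proof}

\section{Transmission along a family of walls}\label{s:comb}

An \emph{$(a,h)$-comb} is a finite family $\cI$ of closed intervals of length $ah$ in $[0,1]$, with consecutive intervals separated by gaps of length $(2-a)h$. We require that the first interval start in $[0,2h]$ and that the last one end in $[1-2h,1]$. For $I\in\cI$ and $j=1,2,3$, let $I(j)$ be the closed interval obtained by shortening $I$ by $jh^2$ at each end. Define
\[
\In(h)=\big[-\tfrac34,-4\sqrt h\,\big]\times\big[-\tfrac12,\tfrac32\big],\qquad
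\Out(h)=\big[\tfrac12,\tfrac52\big]\times\big[4\sqrt h,\tfrac34\big].
\]
Throughout this section $(a,m,H,m')$ is a fixed admissible quadruple.

\subsection{Walls attached to a plateau}

For $\rho>0$ put
\[
E_1=\Big(\big[-\tfrac12,-\rho\big]\times[0,1]\Big)\cup\bigcup_{I\in\cI}\Big(\big[-\tfrac12,\tfrac{13}2\big]\times I(2)\Big),\qquad
E_2=\bigcup_{I\in\cI}\big[\rho,\tfrac{13}2\big]\times I(2).
\]

\begin{proposition}\label{p:race}
There are $\rho,\bar h>0$, depending only on the quadruple, with the following property. Let $h\le\bar h$, let $\cI$ be an $(a,h)$-comb, and let $v$ be a solution with
\[
v(\cdot,0)\ge m-\rho\ \text{ on }E_1,\qquad v(\cdot,0)\ge H-\rho\ \text{ on }E_2 .
\]
Then $v(\cdot,h)\ge m'$ on $\Out(h)$.
\end{proposition}

\begin{proof}
Let $P$ be the path of Definition \ref{d:adm}. By \ref{B1}, \ref{B3} and compactness, we can fix $\rho>0$ such that $\xi(0)\le-3\rho$ and, for every $s\in[0,3]$, the closed disc of center $P(s)$ and radius $s/a+6\rho$ lies in $\cW$. If $Q=(x,z)$ and $|Q-P(s)|\le s/a+4\rho$, then both $Q$ and $(x-\rho,z+\rho)$ belong to $\cW$. Therefore
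\begin{equation}\label{eq:room}
-\tfrac12<x<\tfrac{13}2,\quad\text{and either}\quad z<m-\rho\quad\text{or}\quad(x>\rho\text{ and }z<H-\rho).
\end{equation}
The parameter $s$ will correspond to the time $t=hs/\pi$. The constants in $O(\cdot)$ depend only on $a$ and $\rho$.

\emph{Step 1: the walls survive near the path.} We claim that for small $h$,
\begin{equation}\label{eq:survive}
\begin{gathered}
(Q;y)\text{ is below the graph at time }hs/\pi\\
\text{whenever }s\in[0,3],\quad|Q-P(s)|\le2\rho,\quad y\in I(3),\quad I\in\cI .
\end{gathered}
\end{equation}
Let $y_0$ be the midpoint of $I$, and put $c=\pi/(ah-4h^2)$ and $r=s/a+2\rho$. The interval $|y-y_0|<\pi/(2c)$ is the interior of $I(2)$. By \eqref{eq:room}, the assumption of Lemma \ref{l:wall} holds.

For $y\in I(3)$ we have $\cos(c(y-y_0))\ge\sin(ch^2)$, so $\gamma_c(y-y_0)=O(h\log(1/h))$. Moreover $(c+3/\rho)hs/\pi=s/a+O(h)$. Thus \eqref{eq:life} holds for small $h$, and \eqref{eq:survive} follows.

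\emph{Step 2: the channels fill along the path.} Let $I,I'$ be consecutive intervals of $\cI$. Let $J$ be the closed interval between $I(3)$ and $I'(3)$, with midpoint $y_1$. Its length is $(2-a)h+6h^2$. Put
\[
c'=\frac\pi{(2-a)h+8h^2}=\frac\pi{(2-a)h}+O(1).
\]
As in Step 1, $0\le\gamma_{c'}(y-y_1)\le\rho$ on $J$ when $h$ is small. For $y\in J$ and $0\le t\le3h/\pi$ define
\[
\Phi=\rho-\big|(x,z)-P(\pi t/h)\big|+\gamma_{c'}(y-y_1).
\]
On $\{\Phi\ge0\}$ we have $|(x,z)-P|\le2\rho$.

We check the conditions of Lemma \ref{l:avoid}, with $O$ the interior of $\bR\times J$. The points of $\cK_0$ have $x\le-\rho$, so they are below the graph by \eqref{eq:room} and the assumption on $E_1$. The endpoints of $J$ lie in $I(3)$ and $I'(3)$, so \eqref{eq:survive} gives the rest of (i).

At a zero of $\Phi$ we have $|(x,z)-P|\ge\rho$. Hence $\Phi$ is smooth there, and its gradient in $(x,z)$ has length one. The unit vector $\nu$ parallel to $D\Phi$ then satisfies $1-\nu_y^2=1/(1+\gamma_{c'}'^{\,2})$. By \eqref{eq:gamma},
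\[
\tr_\Pi D^2\Phi\ge c'-1/\rho,\qquad\text{while}\qquad\partial_t\Phi\le\pi|P'|/h .
\]
By \ref{B2}, condition (ii) holds for small $h$.

The set $\cK_t$ moves by translation, so Lemma \ref{l:avoid} shows that it stays below the graph. In particular $(Q;y)$ is below the graph at time $hs/\pi$ whenever $|Q-P(s)|\le\rho$ and $y\in J$.

\emph{Step 3: the filled region stays high.} The intervals $I(3)$ and $J$ together cover $[3h,1-3h]$. Steps 1 and 2 give
\[
v(x,y,hs/\pi)>\zeta(s)\qquad\text{for }|x-\xi(s)|\le\rho,\quad y\in[3h,1-3h].
\]
Let $p=(x,y)\in\Out(h)$ and choose $s$ with $\xi(s)=x$. For small $h$, the disc of center $p$ and radius $3\sqrt h$ lies in the rectangle above. We have $hs/\pi\le h\le(3\sqrt h)^2/5$, so Lemma \ref{l:sphere} gives $v(p,h)\ge\zeta(s)-3\sqrt h$. By \ref{B1} and compactness this is at least $m'$ for small $h$, uniformly in $p$.
\end{proof}

\subsection{Walls next to a plateau created later}

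In the chain, the plateau is not part of the initial data. It is produced after a short time by a much finer comb, and a thin strip separates it from the walls.

\begin{proposition}\label{p:block}
Let $h\le\bar h$, let $\cI$ be an $(a,h)$-comb, and let $\Gamma>0$. There is $h_*>0$ such that the following holds for all $h'\le h_*$. Let $v$ be a regular solution with
\begin{enumerate}[label=\textup{(\roman*)}]
\item $v(\cdot,0)\ge-\Gamma\jb p$ on $\bR^2$;
\item $v(\cdot,0)\ge H$ on $[h',7-h']\times I(1)$ for every $I\in\cI$;
\item $v(\cdot,t')\ge m$ on $\In(h')$ for some $t'\in[0,2h']$.
\end{enumerate}
Then $v(\cdot,t)\ge m'$ on $\Out(h)$ for some $t\in[0,2h]$.
\end{proposition}

\begin{proof}
Let $b=-\Gamma(\jb p+2)$. Increasing $\Gamma$ if necessary, we assume $b\le m$. By \eqref{eq:linear}, $v\ge b$ for $t\le1$. The open set
\[
U=\Big(\big(-\tfrac34,0\big)\times\big(-\tfrac12,\tfrac32\big)\Big)\cup\bigcup_{I\in\cI}\Big(\big(-\tfrac34,7\big)\times\operatorname{int}I(1)\Big)
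\]
contains $E_1$. Choose $\chi_1\in C_c^\infty(U)$ and $\chi_2\in C_c^\infty(U\cap\{x>0\})$, with values in $[0,1]$, such that $\chi_i=1$ on $E_i$. Put
\[
\varphi=b+\chi_1(m-b)+\chi_2(H-m).
\]
Then $\varphi\le H$ everywhere and $\varphi\le m$ for $x\le0$. Also $\varphi\ge m$ on $E_1$ and $\varphi=H$ on $E_2$. Finally $\varphi=b$ outside a compact set $F\subset U$. Neither $\varphi$ nor $F$ depends on $h'$.

Let $d=5\sqrt{h'}$. We claim that for small $h'$,
\begin{equation}\label{eq:offstrip}
v(\cdot,t')+4\sqrt{h'}\ge\varphi\qquad\text{on }\{|x|\ge d\}.
\end{equation}
Outside $F$ this holds because $v\ge b$. The set $F\cap\{x\le-d\}$ is contained in $\In(h')$, so there it follows from (iii). Now let $p\in F\cap\{x\ge d\}$. If $h'$ is small, uniformly in $p$, the disc of center $p$ and radius $4\sqrt{h'}$ lies in one of the rectangles of (ii). Since $t'\le(4\sqrt{h'})^2/5$, Lemma \ref{l:sphere} gives $v(p,t')\ge H-4\sqrt{h'}$. This proves \eqref{eq:offstrip}.

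Apply Proposition \ref{p:strip} to $v+4\sqrt{h'}$ from time $t'$, with $M=1+\sup(\varphi-b)$ and $\eps=\rho/2$. For small $h'$ we obtain a time $t_1=t'+Cd\le h$ at which $v(\cdot,t_1)\ge\varphi-\rho$. Proposition \ref{p:race} now gives the conclusion at time $t=t_1+h$.
\end{proof}

\section{An infinite chain}\label{s:chain}

Let $R$ be the isometry $R(x,y)=(-y,2-x)$. It satisfies
\begin{equation}\label{eq:inout}
R(\Out(h))=\In(h).
\end{equation}
Define the blocks $B_k=R^k\big((0,7)\times(0,1)\big)$ for $k\ge0$. Since $R^2$ is the translation by $(-2,2)$,
\[
B_{2i}=(-2i,7-2i)\times(2i,2i+1),\qquad B_{2j+1}=(-1-2j,-2j)\times(2j-5,2j+2).
\]
Distinct blocks of the same parity are disjoint. A common point of $B_{2i}$ and $B_{2j+1}$ would force both $j<i$ and $i\le j$, so all the blocks are disjoint. They lie in a half-strip contained in $\{-6<x+y<8\}$, and $\jb p$ is comparable to $1+k$ on $B_k$.

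\begin{theorem}\label{t:chain}
Let $a^+,a^-\in(0,2)$ with $a^++a^-=2$. Let $(m_k^\pm)_{k\ge0}$ and $(H_k^\pm)_{k\ge0}$ be real sequences of order $O(1+k)$. Suppose that for all $k$ and both signs,
\[
(a^\pm,m_{k+1}^\pm,H_k^\pm,m_k^\pm)\ \text{ is admissible},\qquad m_k^++m_k^-\ge1 .
\]
Let $g\in C^\infty(\bR^2)$ satisfy $g=O(\jb p)$. Then there is $u_0\in C^\infty(\bR^2)$ with the following properties.
\begin{enumerate}
\item Outside the blocks, $u_0=g$. For $p\in B_k$, $u_0(p)$ is a convex combination of $g(p)$, $H_k^+$ and $-H_k^-$.
\item Problem \eqref{eq:mcf} has a continuum of solutions in $C^\infty(\bR^2\times[0,\infty))$. Two of them satisfy $u^-<u^+$ on $\bR^2\times(0,\infty)$.
\item If $|g|$, $|m_k^\pm|$ and $|H_k^\pm|$ are all at most $M$, these solutions are bounded by $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\Gamma$ such that $|g|\le\Gamma\jb p$ everywhere and $|m_k^\pm|,|H_k^\pm|\le\Gamma\jb p$ on $B_k$. Choose $\Gamma_k$ such that $\Gamma\jb{R^kp}\le\Gamma_k\jb p$ for all $p$.

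\emph{The initial condition.} When $1/(2h)$ is an integer, the intervals
\[
[2jh,(2j+a^+)h]\qquad\text{and}\qquad[(2j+a^+)h,(2j+2)h],\qquad0\le j<1/(2h),
\]
form an $(a^+,h)$-comb $\cI^+(h)$ and an $(a^-,h)$-comb $\cI^-(h)$. We choose numbers $h_k\le2^{-k}/256$ inductively, with $1/(2h_k)$ an integer. For both signs we require:
\begin{itemize}
\item $h_k\le\bar h$, where $\bar h$ is given by Proposition \ref{p:race} for $(a^\pm,m_{k+1}^\pm,H_k^\pm,m_k^\pm)$;
\item $h_{k+1}\le h_*$, where $h_*$ is given by Proposition \ref{p:block} for this quadruple, the comb $\cI^\pm(h_k)$ and the constant $\Gamma_k$.
\end{itemize}
The two sets
\[
F_k^\pm=R^k\Big(\bigcup_{I\in\cI^\pm(h_k)}[h_{k+1},7-h_{k+1}]\times I(1)\Big)
\]
are disjoint compact subsets of $B_k$. Choose $\chi_k^\pm\in C_c^\infty(B_k)$ with values in $[0,1]$ and disjoint supports, such that $\chi_k^\pm=1$ on $F_k^\pm$. Define
\[
u_0=g+\sum_{k\ge0}\Big(\chi_k^+\,(H_k^+-g)+\chi_k^-\,(-H_k^--g)\Big).
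\]
The sum is locally finite, so $u_0$ is smooth. It has the first property of the theorem, and $\pm u_0=H_k^\pm$ on $F_k^\pm$.

\emph{Approximations.} Let $\theta_N\in C_c^\infty(\bR^2)$ equal $1$ on $B_0\cup\dots\cup B_N$ and on $\{|p|\le N\}$. Let $\omega_N\in C_c^\infty(B_{N+1})$ equal $1$ on $R^{N+1}(\Out(h_{N+1}))$. We take both functions with values in $[0,1]$. For $\lambda\in[-m_{N+1}^-,m_{N+1}^+]$, let $u^{N,\lambda}$ be the regular solution given by \ref{A1} with initial value
\[
(1-\omega_N)\,\theta_N\,u_0+\lambda\,\omega_N .
\]
This initial value is bounded in absolute value by $\Gamma\jb p$. On any compact set it equals $u_0$ for large $N$. By \eqref{eq:linear}, fact \ref{A2} applies to every sequence $u^{N,\lambda_N}$. Write $u^{N,\pm}$ for the solution with $\lambda=\pm m_{N+1}^\pm$.

\emph{Transmission.} Fix a sign and put $v_k(p,t)=\pm u^{N,\pm}(R^kp,t)$. We claim that for every $k\le N+1$,
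\begin{equation}\label{eq:induction}
v_k(\cdot,t_k)\ge m_k^\pm\ \text{ on }\Out(h_k)\qquad\text{for some }t_k\in[0,2h_k].
\end{equation}
For $k=N+1$ this holds with $t_k=0$. Suppose that it holds for $k+1$. Since $v_{k+1}(p,t)=v_k(Rp,t)$, identity \eqref{eq:inout} shows that $v_k(\cdot,t_{k+1})\ge m_{k+1}^\pm$ on $\In(h_{k+1})$. This is condition (iii) of Proposition \ref{p:block}, with $h=h_k$ and $h'=h_{k+1}$. Conditions (i) and (ii) hold by construction. So \eqref{eq:induction} holds for $k$.

The set $\Out(h_k)$ contains the disc of center $(\frac32,\frac12)$ and radius $\frac14$. Let $p_k=R^k(\frac32,\frac12)$. By Lemma \ref{l:sphere},
\begin{equation}\label{eq:gap}
u^{N,+}(p_k,t)\ge m_k^+-\tfrac14,\qquad u^{N,-}(p_k,t)\le-m_k^-+\tfrac14
\end{equation}
for all $k\le N$ and $2h_k\le t\le\frac1{80}$.

\emph{Passage to the limit.} Along a common subsequence, $u^{N,+}$ and $u^{N,-}$ converge to solutions $u^+$ and $u^-$ with initial value $u_0$. Lemma \ref{l:comp} gives $u^-\le u^+$, and \eqref{eq:gap} gives
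\[
u^+(p_k,2h_k)-u^-(p_k,2h_k)\ge\tfrac12\qquad\text{for all }k .
\]
The difference $u^+-u^-$ solves a linear, locally uniformly parabolic equation. If it vanished at a point at some time $t>0$, the strong maximum principle would make it vanish on $\bR^2\times[0,t]$. This is impossible because $h_k\to0$. Hence $u^-<u^+$ for $t>0$.

Next let $\mu\in[-m_0^-+\frac14,\,m_0^+-\frac14]$, an interval of length at least $\frac12$. By Lemma \ref{l:comp}, the map $\lambda\mapsto u^{N,\lambda}(p_0,\frac1{80})$ is $1$-Lipschitz. By \eqref{eq:gap} it takes the value $\mu$ at some $\lambda_N$. A subsequence of $u^{N,\lambda_N}$ converges to a solution with initial value $u_0$ and with value $\mu$ at $(p_0,\frac1{80})$. Different values of $\mu$ give different solutions.

Finally, under the assumption of the third property, all the approximate initial values are bounded by $M$. By Lemma \ref{l:comp}, so are all the solutions constructed above.
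\end{proof}

\section{Bounded initial conditions}\label{s:bounded}

\begin{theorem}\label{t:bounded}
Let $n\ge2$ and $\delta>0$. There is $u_0\in C^\infty(\bR^n)$ with $|u_0|\le\delta$ for which \eqref{eq:mcf} has a continuum of solutions $u\in C^\infty(\bR^n\times[0,\infty))$ with $|u|\le\delta$. Two of them satisfy $u^-<u^+$ on $\bR^n\times(0,\infty)$.
\end{theorem}

The proof uses walls and channels of equal thickness. For them, the loss of height in one block can be made arbitrarily small.

\begin{lemma}\label{l:equal}
If $0\le m'<m\le1$, then $(1,m,5,m')$ is admissible.
\end{lemma}

\begin{proof}
Put $\eps=(m-m')/2$ and $\eta=\eps^2/25$, and let
\[
P(s)=\big(-\eta+(1-\eta)s,\ m-\eps\big).
\]
Conditions \ref{B1} and \ref{B2} are immediate. For \ref{B3}, we must show that the closed disc of center $P(s)$ and radius $s$ lies in $\cW$. This disc is contained in $\{-4\eta\le x\le6,\ z<4\}$. It remains to see that it misses the quadrant $\{x\le0,\ z\ge m\}$.

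The distance from $P(s)$ to this quadrant is $(\xi_+^2+\eps^2)^{1/2}$, where $\xi_+=\max(\xi(s),0)\le3$. Since $s\le\xi_++4\eta$,
\[
s^2\le\xi_+^2+24\eta+16\eta^2<\xi_+^2+\eps^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bounded}]
Apply Theorem \ref{t:chain} with
\[
g=0,\qquad a^\pm=1,\qquad H_k^\pm=5,\qquad m_k^\pm=1-2^{-k-2}.
\]
The quadruples are admissible by Lemma \ref{l:equal}. This proves the theorem for $n=2$ and $\delta=5$. The scaling $u\mapsto r\,u(p/r,t/r^2)$ with $r=\delta/5$ gives every $\delta$. For $n>2$, extend the functions so that they do not depend on the remaining variables.
\end{proof}

\begin{remark}
The function $g$ in Theorem \ref{t:chain} is arbitrary. After a scaling and an isometry, the blocks fit in any given half-strip. So every smooth function on $\bR^2$ with at most linear growth can be modified inside any half-strip in such a way that uniqueness fails.
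\end{remark}

\begin{remark}
Smoothness cannot be replaced by uniform continuity in Theorem \ref{t:bounded}. Indeed, let $n=2$ and let $u_0$ be bounded and uniformly continuous. By Lemma \ref{l:sphere}, every solution $u$ is bounded on finite time intervals. Take $f$ as in \ref{A1} with $|f-u_0|\le\eps$, and let $v$ be the regular solution with initial value $f$. Lemma \ref{l:comp} gives $|u-v|\le\eps$. Since $\eps$ is arbitrary, $u$ is unique.
\end{remark}

\section{Proper initial conditions}\label{s:proper}

If $u_0$ tends to infinity, both transmitted heights must decrease as they travel toward the origin. We achieve this by making the walls slightly thinner than the channels.

\begin{theorem}\label{t:proper}
There are $u_0\in C^\infty(\bR^2)$ and $c,C>0$ with
\[
c|p|-C\le u_0(p)\le C\jb p\qquad\text{for all }p,
\]
such that \eqref{eq:mcf} has a continuum of solutions in $C^\infty(\bR^2\times[0,\infty))$. Two of them satisfy $u^-<u^+$ on $\bR^2\times(0,\infty)$.
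\end{theorem}

\begin{lemma}\label{l:unequal}
Let $m\in\bR$ and $H\ge m+4$. Then $(\frac{19}{20},m,H,m-3)$ and $(\frac{21}{20},m,H,m+\frac1{10})$ are admissible.
\end{lemma}

\begin{proof}
For the first quadruple take $P(s)=(-\frac1{100}+\frac{19}{20}s,\ m-2)$. Condition \ref{B1} is immediate, and \ref{B2} reads $\frac{19}{20}<\frac{20}{21}$. With $\xi_+=\max(\xi(s),0)\le3$ we have $\frac{20}{19}s\le\xi(s)+\frac13\le\xi_++\frac13$. So the closed disc of center $P(s)$ and radius $\frac{20}{19}s$ lies in $\{-\frac13\le x\le6,\ z<m+2\}$. It misses the quadrant $\{x\le0,\ z\ge m\}$, because $(\xi_++\frac13)^2<\xi_+^2+4$. This is \ref{B3}.

For the second quadruple take $P(s)=(-\frac1{2000}+s,\ m-\frac1{50}+\frac s4)$. If $\xi(s)\ge\frac12$, then $\zeta(s)\ge m-\frac1{50}+\frac18>m+\frac1{10}$, so \ref{B1} holds. Condition \ref{B2} reads $\frac{\sqrt{17}}4<\frac{20}{19}$. The closed disc of center $P(s)$ and radius $\frac{20}{21}s$ lies in $\{-\frac1{2000}\le x\le6,\ z<m+4\}$. The distance from $P(s)$ to the quadrant is at least
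\[
\max\big(\tfrac1{50}-\tfrac s4,\ s-\tfrac1{2000}\big).
\]
The first term exceeds $\frac{20}{21}s$ for $s\le\frac1{70}$, and the second does so for $s\ge\frac1{70}$. This is \ref{B3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:proper}]
Apply Theorem \ref{t:chain} with $g=\jb p$ and
\[
a^+=\tfrac{19}{20},\quad m_k^+=3k+1,\quad H_k^+=3k+8,\qquad
a^-=\tfrac{21}{20},\quad m_k^-=1-\tfrac k{10},\quad H_k^-=5-\tfrac k{10}.
\]
The quadruples are admissible by Lemma \ref{l:unequal}, and $m_k^++m_k^-\ge2$. On $B_k$, the value $u_0(p)$ is a convex combination of $\jb p$, $3k+8$ and $\frac k{10}-5$. Since $\jb p$ is comparable to $1+k$ on $B_k$, the bounds on $u_0$ follow.
\end{proof}

\section{Conclusion}

We have shown that an entire graph does not determine its mean curvature flow when $n\ge2$, even if it is smooth and lies in an arbitrarily thin slab. Together with the known results for curves, this shows that uniqueness holds for all smooth entire graphs if and only if $n=1$. The missing datum is a height prescribed at infinity, which thin walls carry into a bounded region in an arbitrarily short time. Barriers with infinite boundary values let us follow this height through one block at a time, with only a crude bound on the rest of the solution.

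Two questions remain. We made no attempt to optimize the thicknesses $h_k$, and we do not know the optimal growth of $Du_0$ that guarantees uniqueness for bounded data. We also constructed proper examples only for $n=2$, since extending a function trivially to more variables destroys properness.

\end{document}
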